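# The Picard group of a Severi variety is finite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Diaz–Harris conjecture: the variety of irreducible nodal plane curves of given degree and genus has finite Picard group. The main tool is a Lefschetz theorem which says that, in a range of degrees, the topology of a Severi variety is concentrated near the unions of lines.

## Introduction

We work over $\mathbb C$, and cohomology has rational coefficients. Put $p(m)=(m-1)(m-2)/2$. Let $V=V_{d,g}$ be the Severi variety of irreducible plane curves of degree $d$ and geometric genus $g$ whose only singularities are $\delta=p(d)-g$ nodes. It is smooth, and Harris [H] proved that it is irreducible. Diaz and Harris [DH] studied its divisor classes and conjectured that $\operatorname{Pic}V$ is torsion; see also [HM, Conjecture 2.49].

**Theorem A.** *For all $d\ge2$ and $0\le g\le p(d)$, the group $\operatorname{Pic}V_{d,g}$ is finite.*

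In particular, the rational divisor class group of any normal partial compactification of $V$ is spanned by boundary divisors.

**Previous results.** To my knowledge, the conjecture was known only when $\delta$ is small (see [MX]) or $d$ is large compared with $g$. In the latter case it reduces to Harer's theorem [Har] on $\operatorname{Pic}\mathcal M_g$; see [DH, E].

The companion conjecture for Hurwitz spaces was proved in various ranges by Deopurkar–Patel [DP], Mullane [Mu] and Landesman–Levy [LL], and recently in full by Wen [W]. By [DP, Theorem B] it is equivalent to the analogous statement for certain Severi varieties on the Hirzebruch surfaces $\mathbb F_m$ with $m\ge2(g+d-1)/(d-1)$. This does not cover the plane: for $g>d-2$, projections of plane curves fill only a proper subvariety of the Hurwitz space. We use none of these results.

**The Lefschetz theorem.** Treger [Tr] proposed studying global properties of Severi varieties by splitting off lines with hyperplane sections and contracting by a group action. We also use lines and a contracting action, but we replace the hyperplane sections by a single Morse function.

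Fix a line $L_\infty$. Let $U=U_d$ be the space of curves of degree $d$ meeting $L_\infty$ in $d$ distinct points. All these curves are reduced. Let $\mathcal A\subset\mathbb P^d$ be the space of such $d$-tuples of points. In suitable coordinates, the fibre $U_a$ over $a\in\mathcal A$ is the affine space of polynomials
$$f=\prod_{i=1}^d(y-a_ix)+\text{terms of lower degree}.$$
The curve $f=0$ has asymptotes $y=a_ix+b_i$. The vector $b=b(f)\in\mathbb C^d$ is a linear coordinate system on the degree $d-1$ part of $f$.

Homotheties of $\mathbb C^2$ give an action of $\mathbb C^*$, which is free where $b\ne0$. For an invariant variety $W$ over $U$, write $W'=(W\cap\{b\ne0\})/\mathbb C^*$. The map $b:U_a'\to\mathbb P^{d-1}$ has a section given by unions of lines, and we identify $\mathbb P^{d-1}$ with its image. Put $V^\circ=V\cap U$ and $V_a=V\cap U_a$.

**Theorem B.** *Let $\Pi\subset\mathbb P^{d-1}$ be a linear subspace of dimension $k\geq0$, and put $M=V_a'\cap b^{-1}(\Pi)$. For every open neighbourhood $\mathcal N$ of $\Pi$ in $U_a'$, there is a closed subset $M_+\subset M$, contained in $\mathcal N$, such that $(M,M_+)$ is $k$-connected. In particular, every component of $M$ meets $\mathcal N$, and $H^j(M)\to H^j(M\cap\mathcal N)$ is injective for $j\le k$.*

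The case $k=0$ recovers Harris's theorem that every component of a Severi variety degenerates to unions of lines. The case $k=2$ reduces Theorem A to line arrangements with at worst a quadruple point, where it becomes a problem about graphs.

The use of differentials with imaginary periods in §2 is inspired by Grushevsky and Krichever's proof of Diaz's theorem [GK]. The index estimate follows Andreotti–Frankel [AF]. Sections 5 and 6 are modelled on Keel's relations [K] and on Arbarello–Cornalba [AC].

**Results used.** Besides standard deformation theory and Morse theory, we use the following.

1. $V$ is irreducible, and monodromy is transitive on the nodes [H].
2. The irreducible nodal curves of given class and geometric genus on a Hirzebruch surface form an irreducible variety, if there are any [Ty].
3. If $W$ is smooth and connected, $b:W\to\mathbb P^n$ is a smooth morphism, and $\Pi$ is a general linear subspace of dimension $k\ge1$, then $(W,b^{-1}\Pi)$ is $k$-connected. This is a special case of [GM, Part II, §1.1].
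4. $\operatorname{Pic}(\mathcal M_{g,n})_{\mathbb Q}$ is spanned by $\kappa_1$ and the cotangent classes [AC]. We need this only for $g\le3$.

## 1. Reductions

It suffices to prove that $\operatorname{Pic}V$ is torsion. In that case $\operatorname{Pic}^0$ of a smooth compactification is countable, hence zero, so $\operatorname{Pic}V$ is also finitely generated. If $\delta=0$, then $V$ is the complement of a hypersurface in projective space. So assume $\delta\ge1$.

We recall a computation from [DH]. Let $\pi:\mathcal C\to V$ be the family of normalizations, $K$ its relative canonical class, $H$ the pullback of a line, and $D\subset\mathcal C$ the preimage of the nodes. Put $A=\pi_*(H^2)$, $B=\pi_*(HK)$ and $\kappa=\pi_*(K^2)$. Then $A$ is the hyperplane class of $V$, and adjunction gives $K+D=(d-3)H+\pi^*A$.

The curves are immersed, $D$ is étale over $V$, and the two branches at a node span the tangent plane. These facts give, respectively,
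$$\pi_*(3H^2+3HK+K^2)=0,\qquad \pi_*(D(K+D))=0,\qquad \pi_*(D(2K+3H))=0.$$
Thus $\kappa=-3A-3B$, and
$$\big(2\delta+(d-3)(2d-3)\big)A-(d-3)B=0,\qquad (6d+4g-7)A+(2d-3)B=0.$$
The determinant of this system is positive, so $A,B,\kappa$ are torsion.

The complement $V\setminus V^\circ$ consists of the curves tangent to $L_\infty$ and the curves with a node on $L_\infty$. Each of these two divisors is the image of a fibre of a $PGL_3$-equivariant map from an irreducible variety to the dual plane, by (1). The stabilizer of $L_\infty$ is connected, so both divisors are irreducible. Their classes are rational multiples of $\pi_*(H(H+K))$ and $\pi_*(HD)$, hence torsion. So **it suffices to prove that $\operatorname{Pic}V^\circ$ is torsion.**

Suppose $\delta\le2$. Ordering the nodes gives a finite étale cover of $V^\circ$. This cover is open in a projective bundle over an open subset of $(\mathbb C^2)^\delta$, so its Picard group is generated by $A$. This settles the case $\delta\le2$.

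Suppose $\delta\ge3$ and $g\le3$. Then $d\ge2g-1$. Ordering the points $p_i$ at infinity gives a finite étale cover of $V^\circ$. It is open in the vector bundle over $\mathcal M_{g,d}$ with fibre $H^0(\mathcal O(\sum p_i))^{\oplus2}$. By (4), its rational Picard group is spanned by $\kappa$ and the cotangent classes. By transversality to $L_\infty$, the cotangent classes come from the ordered configuration space of $d$ points on $L_\infty$, whose Picard group is torsion. This settles the case $g\le3$.

From §3 on we assume
$$g\ge4,\qquad\delta\ge3,\qquad\text{and hence } d\ge6.$$

## 2. Proof of Theorem B

The nodes of an irreducible nodal curve impose independent conditions on curves of degree at least $d-3$. Hence $V^\circ\to\mathcal A$ and $b:V_a\to\mathbb C^d$ are smooth, and the fibres of $b$ have dimension $\binom d2-\delta=g+d-1$. So $M$ is smooth of dimension
$$N=g+d-1+k.$$

The action on $U_a$ has positive weights, and $U_a'$ is a smooth open subset of the associated weighted projective space $\mathbb P$. Embed $\mathbb P$ by the monomials of a sufficiently divisible weighted degree $e$. Let $\|f\|^{2e}$ be a constant times the sum of their squared moduli.

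Then $\|f\|$ is homogeneous of degree one, and the Levi form $\Omega$ of $\log\|f\|$ descends to a positive definite form on $U_a'$. Choose the constant so that, for every $f$ other than the cone point, the projection $x:\{f=0\}\to\mathbb C$ is unramified over $|x|\ge\|f\|/2$. This is possible by homogeneity and compactness.

### The Morse function

Let $f\in V_a$. Let $C$ be its normalization, with points $p_1,\dots,p_d$ at infinity. For $r\in\mathbb R^d$ with $\sum r_i=0$, there is a harmonic function $u$ on $C\setminus\{p_i\}$, unique up to a constant, such that
$$u=r_i\log|x|+c_i+o(1)\quad\text{at }p_i.$$
Put
$$\mathcal E_f(r)=\sum r_ic_i,\qquad Q_f(r)=\mathcal E_f(r)+|r|^2\log\|f\|.$$
The quadratic form $Q_f$ is unchanged by homotheties. Green's formula gives
$$\frac1{2\pi}\int_{|x|\le R}|du|^2=|r|^2\log R+\mathcal E_f(r)+o(1)\qquad(R\to\infty).\tag{2.1}$$
On the $i$-th sheet over $\|f\|/2<|x|<R$, the flux of $u$ is $2\pi r_i$. By Cauchy–Schwarz, this sheet contributes at least $r_i^2\log(2R/\|f\|)$ to the left side. Thus $Q_f(r)\ge|r|^2\log2$.

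Put $v=(1,2,\dots,d)$ and define a function on $M$ by
$$\Phi(f)=\min\Big\{Q_f(r):\ \sum r_i=0,\ \ r\cdot v=1\Big\}.$$

**Lemma 2.1.** *$\Phi$ is bounded above on $M\setminus\mathcal N$.*

*Proof.* Take a sequence in $M\setminus\mathcal N$. After passing to a subsequence, represent it by $f_\nu\to f_0$ with $\|f_\nu\|=1$. The limit is not a union of lines, since otherwise its class would lie in $\Pi\subset\mathcal N$. So two points $p_i,p_j$ lie on the same irreducible component of $f_0=0$.

Let $r=(e_i-e_j)/(i-j)$, where $e_1,\dots,e_d$ is the standard basis. Join $p_i$ to $p_j$ by an arc in the smooth locus. A suitable multiple of a Poincaré dual of this arc gives a closed real $1$-form $\eta$ supported away from the singular points. We can arrange that $\eta=r_l\,d\arg x$ on the $l$-th sheet over $|x|\ge2$, for every $l$.

The family of curves is smoothly trivial near the support of $\eta$. So we get such forms $\eta_\nu$ on the curves $C_\nu$, with bounded $L^2$ norms over $|x|\le2$. Stokes' theorem gives
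$$\int_{|x|\le R}du\wedge\eta_\nu=2\pi\big(|r|^2\log R+\mathcal E_{f_\nu}(r)\big).$$
Now use $2\int du\wedge\eta_\nu\le\int|du|^2+\int|\eta_\nu|^2$ and (2.1). We obtain
$$2\pi\big(|r|^2\log R+\mathcal E_{f_\nu}(r)\big)\le2\pi|r|^2\log R+O(1),$$
with a bound independent of $\nu$ as $R\to\infty$. Hence $\Phi(f_\nu)\le \mathcal E_{f_\nu}(r)$ is bounded above. ∎

**Lemma 2.2.** *$\Phi$ is smooth. Near each $f_0\in M$ there is a function $\psi$ with Levi form at least $\Omega/|v|^2$, such that $\psi-\Phi$ has a critical point at $f_0$ with Hessian of real rank at most $g+d-2$.*

*Proof.* Choose a local holomorphic lift from $M$ to $V_a$, and a continuously varying canonical dissection of $C$ avoiding the $p_i$. Let $\omega=(\omega_1,\dots,\omega_g)$ be the normalized holomorphic differentials, and $\tau$ the period matrix. Let $\omega_r$ be the differential of the third kind with residue $-r_i$ at $p_i$ and zero $A$-periods.

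Integrating from a base point inside the dissected surface, put
$$\zeta(r)=\sum r_i\int^{p_i}\omega,\qquad G(r)=\sum r_i\lim_{q\to p_i}\Big(\int^q\omega_r-r_i\log x(q)\Big).$$
Both depend holomorphically on $f$. By reciprocity, the $B$-periods of $\omega_r$ are $-2\pi i\,\zeta(r)$.

For $\xi\in\mathbb R^g$, the form $\omega_r+2\pi i\,\xi\cdot\omega$ therefore has imaginary periods exactly when $(\operatorname{Im}\tau)\xi=\operatorname{Im}\zeta(r)$. For this $\xi$, the real part of its integral is $u$. Thus $\mathcal E_f(r)=\operatorname{Re}G(r)-2\pi\,\xi\cdot\operatorname{Im}\zeta(r)$. Equivalently, $Q_f(r)=\min_{\xi\in\mathbb R^g}P_f(r,\xi)$, where
$$P_f(r,\xi)=\operatorname{Re}G(r)-4\pi\,\xi\cdot\operatorname{Im}\zeta(r)+2\pi\,\xi^{t}(\operatorname{Im}\tau)\xi+|r|^2\log\|f\|.$$
For fixed $(r,\xi)$, the first three terms are pluriharmonic in $f$. For fixed $f$, the quadratic form $P_f$ is positive definite, because $Q_f$ and $\operatorname{Im}\tau$ are.

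So $\Phi(f)$ is the minimum of $P_f$ on a fixed real affine space of dimension $g+d-2$. The minimizer $\gamma(f)$ depends smoothly on $f$. Put $\psi(f)=P_f(\gamma(f_0))$. Its Levi form is $|r|^2\Omega$, where $r$ is the first component of $\gamma(f_0)$, and $|r|\ge1/|v|$. Finally,
$$\psi(f)-\Phi(f)=P_f\big(\gamma(f)-\gamma(f_0)\big),$$
which gives the rank bound. ∎

### Morse theory

Choose weighted homogeneous polynomials $q_j$ of a common degree $e'$ that cut out $\overline M\setminus M$ in $\mathbb P$. The function
$$\theta=2e'\log\|f\|-\log\sum|q_j|^2$$
is proper and bounded below on $M$. Its Levi form is at most $2e'\Omega$. Fix $\lambda>0$ with $2e'\lambda<1/|v|^2$.

For $\mu\ge0$, the function $\lambda\theta-(1+\mu)\psi$ has negative definite Levi form. As in [AF], its real Hessian is negative definite on a subspace of dimension $N$. By Lemma 2.2:

$(*)$ At a critical point of $\lambda\theta-(1+\mu)\Phi$ with $\mu\geq0$, the Hessian is negative definite on a subspace of dimension $N-(g+d-2)=k+1$.

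By Lemma 2.1, we can choose a regular value $c$ of $\Phi$ such that $M_+=\{\Phi\ge c\}$ lies in $\mathcal N$. On the manifold with boundary $M_-=\{\Phi\le c\}$, the function $F=\lambda\theta-\Phi$ is proper and bounded below.

By $(*)$, its interior critical points have index at least $k+1$. Consider a boundary point where $dF=\mu\,d\Phi$ with $\mu\ge0$. There the Hessian of $F|_{\partial M_-}$ is the restriction of the Hessian of $F-\mu\Phi$ to a hyperplane, so it has index at least $k$. These bounds persist when we make $F$ Morse by a perturbation that is small in the strong $C^2$ topology.

Morse theory on a manifold with boundary (see [La]) builds $M_-$ from a collar of $\partial M_-$. It attaches a $j$-cell for each interior critical point of index $j$. It attaches a $(j+1)$-cell for each boundary critical point of index $j$ at which $F$ increases outward. The other boundary critical points have no effect. All these cells have dimension at least $k+1$, so $(M,M_+)$ is $k$-connected. ∎

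## 3. The Severi variety near a union of lines

Let $X=X_{d,g}$ be the normalization of the closure of $V^\circ$ in $U$. It contains $V^\circ$ as an open subset. Let $TN$ and $TR$ be the closures in $X$ of the loci of irreducible genus $g$ curves with one tacnode, respectively one ordinary triple point, and otherwise nodes. We use the same notation in low degrees.

### Local models

**Lemma 3.1.** *Let $m\le4$. There is exactly one point of $X_{m,h}$ over a union of $m$ concurrent lines. The variety $X_{m,h}$ is smooth unless $m=4$ and $h=\epsilon\in\{0,1\}$.*

*In these two cases there is a small resolution $Y_\epsilon\to X_{4,\epsilon}$. Its nontrivial fibres lie over the concurrent lines, and they are smooth rational curves with nef conormal bundle. On these curves the following hold.*

* *For $\epsilon=0$, the divisor $TR$ has positive degree. The local divisor of reducible curves that separates the four lines into two groups has degree $-1$ for a partition $1+3$, and degree $+1$ for a partition $2+2$.*
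* *For $\epsilon=1$, the divisor $TR$ is empty and $TN$ has degree $-2$. The divisors of reducible curves correspond to the partitions $1+3$, and they have positive degree.*

*Proof.* If there are no nodes, then $X_{m,h}=U_m$. If there is one node, then $X_{m,h}$ is the smooth variety of pairs (curve, singular point).

For $\epsilon=0$, let $Y_0$ be the part of $\overline{\mathcal M}_{0,0}(\mathbb P^2,4)$ over $U_4$. Its stable maps have no automorphisms, so $Y_0$ is smooth [FP]. A positive-dimensional fibre over $U_4$ requires a contracted subtree meeting four branches. So such fibres occur only over concurrent lines, and they equal $\overline{\mathcal M}_{0,4}$.

The conormal bundle of a fibre is an extension of trivial bundles and the four cotangent lines, each of which is $\mathcal O(1)$. The stated degrees of the boundary divisors are the standard ones.

The four points at infinity give, locally over $U_4$, a map $Y_0\to\overline{\mathcal M}_{0,4}$ that is an isomorphism on each exceptional curve. Projection from the triple point shows that on $TR$ this map is the cross-ratio of the slopes $a_i$. So $TR$ meets an exceptional curve in at most one point. It does meet it, as one sees by applying homotheties.

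For $\epsilon=1$, let $Y_1\subset U_4\times\operatorname{Hilb}^2\mathbb C^2$ consist of the pairs $(f,Z)$ with $f\in I_Z^2$. The ideal $I_Z^2$ imposes six independent conditions on cubics. Hence $Y_1$ is smooth and irreducible, and it is proper and birational over $X_{4,1}$.

If $Z$ is nonreduced, then $f$ vanishes to order four along the line spanned by $Z$. Infinite fibres therefore occur only over concurrent lines, and they are punctual Hilbert schemes $\mathbb P^1$. The normal bundle of such a fibre is a subbundle of $\mathcal O^{\oplus n}\oplus\mathcal O(-2)$, so its dual is nef.

The divisor $TN$ is the locus where $Z$ is nonreduced, which has degree $-2$. A reducible curve in codimension one is a line plus a cubic, with $Z$ on the line. The corresponding divisor meets the exceptional curve only at the direction of that line. Finally, an irreducible quartic of genus one has no triple point. ∎

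Call a curve *good* if its singularities are ordinary points of multiplicity at most four, and the linear system maps onto the sum of their Tjurina algebras.

An ordinary point of multiplicity $m\le4$ is analytically isomorphic to its tangent cone, and $U_m$ is a versal deformation of that cone. So at a good curve, up to smooth factors, $U$ is the product of the germs $U_m$ over the singular points.

A branch of a nodal locus in $U_m$ is given by a partition of the $m$ lines into *blocks*, together with a genus for each block. Its normalization is a product of the varieties in Lemma 3.1. Thus a point of $X$ over a good curve is a choice of blocks and genera at every singular point, such that the nearby curves are irreducible of genus $g$. Near that point, $X$ is the product of the corresponding local models and a smooth factor. A node is *assigned* if its branches lie in different blocks, so that it persists.

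**Lemma 3.2.** *A union of lines is good if, apart from nodes, it has at most two triple points, or one quadruple point.*

*Proof.* For a point $P$ of multiplicity $m$, let $R_P$ be the product of the lines missing $P$. The polynomials $qR_P$ with $\deg q\le m$ span the Tjurina algebra at $P$. At any other point, of multiplicity $m'$, they vanish to order at least $m'-1$. In particular they vanish in the Tjurina algebras of all other nodes.

If $P$ and $P'$ are both triple points, adjust the cubic part of $q$ at $P$ so that $q(P')=0$. This does not change the class at $P$, and it kills the class at $P'$. Surjectivity follows by triangularity. ∎

### Graphs

In what follows, $\Gamma$ denotes a connected simple graph on $\{1,\dots,d\}$ with $g+d-1$ edges. Smoothing the nodes indexed by the edges of $\Gamma$ defines a point of $X$ over each nodal union of $d$ labelled lines. Since $X\to U$ is finite, this extends to all labelled unions of lines in $U$. In particular we get morphisms
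$$s_\Gamma:\mathbb P^{d-1}\to X_a'.$$
Suppose the lines indexed by $I$ pass through a singular point of a good arrangement. The blocks at that point are the components of the induced graph $\Gamma|_I$, and their genera are the first Betti numbers. Every point of $X$ over a good arrangement arises from some $\Gamma$.

If a triple $T$ of vertices spans exactly two edges, a *move on $T$* replaces these by another two of the three possible edges. Graphs related by a move on $T$ give the same point of $X$ whenever the lines of $T$ are concurrent.

**Lemma 3.3.** *Any two graphs $\Gamma$ are related by a sequence of moves.*

*Proof.* If vertex $1$ is not adjacent to all others, choose a path $1,j,l$ such that $1l$ is not an edge, and replace $jl$ by $1l$. Repeating this, we may assume that $1$ is adjacent to all vertices.

Let $i,j,l\ne1$, with $ij$ an edge and $il$ a non-edge. We can replace $ij$ by $il$. If $jl$ is an edge, this is one move. Otherwise, replace $1l$ by $il$, then $ij$ by $jl$, then $jl$ by $1l$. The line graph of $K_{d-1}$ is connected, so these slides relate any two edge sets of the same size. ∎

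**Proposition 3.4.** *Every $V_a$ is irreducible. A line bundle on $V_a'$ with zero first Chern class in $H^2(V_a')$ is torsion.*

*Proof.* Let $\Pi$ be a general line. Its points are arrangements with nodes and at most one triple point. Its preimage $S=\bigcup_\Gamma s_\Gamma(\Pi)$ in $X_a'$ is connected by Lemma 3.3.

The variety $X'$ is smooth along $S$. Varying the slopes gives local sections of $X'\to\mathcal A$ through the points of $S$, so $X_a'$ is smooth along $S$ too. Hence only one irreducible component of $X_a'$ meets $S$.

Every component of $V_a'$ dominates $\mathbb P^{d-1}$, so it meets $M$. By Theorem B its closure meets $S$. Thus $V_a'$ is irreducible, and so is $V_a$.

Let $\mathrm{Alb}$ be the Albanese variety of a smooth compactification of $V_a'$. By (3) and Theorem B, the map $H^1(\mathrm{Alb})\to H^1(M\cap\mathcal N)$ is injective for every $\mathcal N$. The Albanese map extends across the smooth locus of $X_a'$. It is constant on $S$, a connected union of rational curves. So for small $\mathcal N$, it maps $M\cap\mathcal N$ into a ball. Hence $\mathrm{Alb}=0$.

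A line bundle with zero first Chern class extends to the compactification with Chern class in the span of the boundary divisors. Since $\mathrm{Alb}=0$, it is torsion on $V_a'$. ∎

## 4. Local invariants of a divisor

Let $\Sigma\subset X$ be the set of points over good curves with one quadruple point and otherwise nodes, at which the four branches form one block of genus $\epsilon\in\{0,1\}$. The set $X^{\rm reg}\cup\Sigma$ is open.

The local resolutions of Lemma 3.1 glue to a $\mathbb C^*$-equivariant resolution $Y$ of this set. Indeed, each is the unique small modification on which $TR$, respectively $-TN$, is relatively ample.

Let $\alpha$ be a $\mathbb C^*$-invariant $\mathbb Q$-divisor on $X$. For $\sigma\in\Sigma$, let $n(\sigma)$ be the degree of its strict transform on the exceptional curve over $\sigma$. This is locally constant on $\Sigma$.

**If $n(\sigma)=0$, then $\alpha$ is $\mathbb Q$-Cartier at $\sigma$.** Indeed, the symmetric powers of the conormal bundle have no $H^1$. So a line bundle of degree zero is trivial on the formal neighbourhood of the exceptional curve. By the theorem on formal functions it is trivial near that curve, and the resolution is small.

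### Types

For $z=(m,h)$, put $h(z)=h$ and $c(z)=p(m)-h$. A *leg* is a pair $(z;\mu)$ with $m,\mu\ge1$ and
$$h(z)\ge\mu-1,\qquad c(z)\ge\tbinom{\mu-1}2.\tag{4.1}$$
These inequalities hold exactly when there is a connected graph with $m$ vertices and $m+h-\mu$ edges that has $\mu$ marked, pairwise nonadjacent vertices. An *$s$-type of genus $\epsilon$* is a multiset of legs with
$$\sum\mu=s,\qquad\sum z=(d,g-\epsilon).$$

Given $\sigma\in\Sigma$, normalize the quadruple point and the assigned nodes of its curve. To each connected component, attach the data $((m,h);\mu)$. Here $m$ is its degree, $\mu$ is the number of branches of the quadruple point that it contains, and $h-\mu+1$ is its arithmetic genus. We call this multiset, together with $\epsilon$, the type of $\sigma$. It is locally constant on $\Sigma$.

Suppose $\sigma$ comes from $\Gamma$, over an arrangement in which the lines of $I$ are concurrent. Its legs are the components of the graph obtained from $\Gamma$ by deleting the edges inside $I$. So the types of such points are exactly the $4$-types of genus $0$ and $1$.

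**Lemma 4.1.** *The number $n(\sigma)$ depends only on the type of $\sigma$.*

*Proof.* We may smooth the unassigned nodes while staying in $\Sigma$. Fix a type, and consider the curves of that type with all nodes assigned. Once the position of the quadruple point is fixed, they are parametrized by an open subset of a product of Severi varieties of $\mathbb F_1$. By (2) and the connectedness of $PGL_3$, the corresponding points of $\Sigma$ form a connected set. ∎

We write $n_0$ and $n_1$ for the resulting functions on $4$-types of genus $0$ and $1$.

### A degree formula

Fix $a$, and let $\Pi\subset\mathbb P^{d-1}$ be a general plane. For a triple $T$, let $H_T\subset\Pi$ be the line on which the lines of $T$ are concurrent.

The equation of $H_T$ involves exactly the $b_i$ with $i\in T$. So three of these equations on $\mathbb P^{d-1}$ can be dependent only if their triples lie in a common set of four indices. Thus $\Pi$ contains one point $P_I$ for each $4$-set $I$, and all its other points have at most two triple points. By Lemma 3.2, all the arrangements in $\Pi$ are good.

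Let $\widetilde\Pi$ be the blow-up of $\Pi$ at the $P_I$, with exceptional curves $E_I$.

**Lemma 4.2.** *The map $s_\Gamma|_\Pi$ lifts to $\widetilde\Pi\to Y'$. The degree of $\alpha$ on $E_I$ is*
$$\nu(\Gamma,I)=\begin{cases}n(s_\Gamma(P_I))&\text{if }\Gamma|_I\text{ is a star }K_{1,3}\text{ or a 4-cycle},\\0&\text{otherwise.}\end{cases}$$

*Proof.* We need only consider $s_\Gamma(P_I)\in\Sigma$. In the local model $U_4$, the germ of $\Pi$ at $P_I$ maps to the locus of unions of four lines. It is transverse there to the concurrent ones, since its first-order deformations are the displacements of the four branches modulo translations.

If $\Gamma|_I$ is a star, the stable map is obtained by stabilizing three colliding points on the central line. The lift exists on the blow-up, and it maps $E_I$ isomorphically onto $\overline{\mathcal M}_{0,4}$. If $\Gamma|_I$ is a path, each line carries at most two gluing points. The lift then exists before blowing up.

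If $\Gamma|_I$ has four edges, the subscheme $Z$ consists of the two assigned nodes. For a 4-cycle, their difference gives coordinates transverse to the concurrent locus. So $E_I$ maps isomorphically onto the punctual Hilbert scheme. Otherwise the two nodes lie on a common line. Then $Z$ is a divisor on that line, and the lift exists before blowing up. ∎

Let $w(\Gamma)$ be the degree of $s_\Gamma^*\alpha$ on a general line of $\Pi$, and put
$$u_T(\Gamma)=\sum_{l\notin T}\nu(\Gamma,T\cup\{l\}).$$
The degree of $\alpha$ on the strict transform of $H_T$ is $w(\Gamma)-u_T(\Gamma)$. Two graphs related by a move on $T$ give the same map on this curve. Therefore
$$w(\Gamma)-u_T(\Gamma)\ \text{ is unchanged by a move on }T.\tag{4.2}$$

## 5. Five-point relations

Take a $5$-type of genus $\epsilon\in\{0,1,2\}$. Label its five marked branches by $J=\{0,1,2,3,4\}$ in any way. We obtain $4$-types from it by *merging* branches.

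* If $\epsilon=0$ or $1$, choose two branches $i,j$. Replace the leg or legs containing them by a single leg, adding the $z$'s and the $\mu$'s, and then lower $\mu$ by one. The result has genus $\epsilon$. Write $[ij]$ for its value under $n_\epsilon$.
* If $\epsilon=2$, choose three branches $i,j,l$. Do the same, and also add $(0,1)$ to the new $z$. The result has genus $1$. Write $[ijl]$ for its value under $n_1$.

In terms of graphs, a merge joins one marked vertex to one or two others and then unmarks it. So the result satisfies (4.1).

**Proposition 5.1.**

(i) *If $\epsilon=0$, then $[01]+[23]=[02]+[13]$.*

(ii) *Suppose $n_0$ vanishes identically. If $\epsilon=1$, all $[ij]$ are equal. If $\epsilon=2$, all $[ijl]$ are equal.*

*Proof.* Realize the legs as the components of a graph $\Theta$ on $d$ vertices, with marked set $J$. Put $T=\{0,1,2\}$ and $T'=\{0,3,4\}$. Define $\Gamma_{ij}$ by adding the following edges to $\Theta$:

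* the two-edge path on $T$ with centre $i$;
* the two-edge path on $T'$ with centre $j$;
* no further edge if $\epsilon=0$, the edge $13$ if $\epsilon=1$, and the edges $13$ and $14$ if $\epsilon=2$.

These graphs are connected and have $g+d-1$ edges.

By (4.2), $w-u_T$ is independent of $i$, and $w-u_{T'}$ is independent of $j$. So the mixed second difference of $u_T-u_{T'}$ in $(i,j)$ vanishes.

For $l\notin J$, changing $j$ changes neither the induced graph on $T\cup\{l\}$ nor the associated type. By Lemma 4.1, the term $\nu(\Gamma_{ij},T\cup\{l\})$ contributes nothing to the mixed difference. The same holds for $T'\cup\{l\}$.

The remaining terms have $I=J\setminus\{l\}$ for some $l\in J$. Their type is the merge of $l$ with its neighbours in $J$. Listing the induced stars and 4-cycles gives the following contributions to $u_T-u_{T'}$. In the last two rows we use $n_0=0$.

| $\epsilon$ | $\Gamma_{00}$ | $\Gamma_{03}$ | $\Gamma_{20}$ | $\Gamma_{23}$ |
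|---|---|---|---|---|
| 0 | $[03]+[04]-[01]-[02]$ | $[34]$ | $-[12]$ | $0$ |
| 1 | $0$ | $0$ | $[04]$ | $[34]$ |
| 2 | $0$ | $0$ | $[013]+[014]-[012]$ | $[134]$ |

In each row, the two outer entries have the same sum as the two inner entries. This holds for every labelling.

For $\epsilon=0$, we get $[01]+[02]-[12]=[03]+[04]-[34]$. Two relabellings of this are
$$[01]+[04]-[14]=[02]+[03]-[23],$$
$$[01]+[14]-[04]=[12]+[13]-[23].$$
Adding them shows that $[01]+[23]$ is the average of $[02]+[13]$ and $[03]+[12]$. By symmetry, the three sums are equal.

For $\epsilon=1$, we get $[04]=[34]$, which implies the claim.

For $\epsilon=2$, we get $[134]=[013]+[014]-[012]$. The right side is symmetric in $0$ and $1$. So $[134]=[034]$, which implies the claim. ∎

## 6. Removing the local invariants

**Proposition 6.1.** *After adding to $\alpha$ an invariant $\mathbb Q$-divisor supported on $X\setminus V^\circ$, we have $n_0=n_1=0$.*

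Put $\bar z=(d,g)-z$. Let $\Delta_z=\Delta_{\bar z}$ be the closure in $X$ of the locus over nodal curves with two components whose degrees and geometric genera are $z$ and $\bar z$.

Near a point of $\Sigma$ with all nodes assigned, $\Delta_z$ is a union of local divisors from Lemma 3.1. It consists of those whose partition splits no leg and produces components $z$ and $\bar z$. The degrees of $TR$ and $TN$ on exceptional curves depend only on $\epsilon$.

We say that a leg $(z;\mu)$ can be *raised* if $(z;\mu+1)$ also satisfies (4.1). Raising a leg of a $4$-type gives a $5$-type of the same genus. The original type is recovered by merging two branches of that leg.

### Genus zero

Consider the following test types. They satisfy (4.1) because $g\ge4$ and $\delta\ge3$.

* (a) $\{((d,g);4)\}$.
* (b) $\{(z;2),(\bar z;2)\}$, whenever both are legs.
* (c) $\{(z;1),(\bar z;3)\}$, for $z=(m,0)$ with $c(\bar z)\ge1$.
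* (d) $\{(\bar z;2),((1,0);1),((m-1,0);1)\}$, for $z=(m,0)$ with $m\ge2$ and $c(\bar z)=0$. There is at most one such $z$.

On (a), $TR$ has nonzero degree and every $\Delta_z$ has degree zero. On a type in (b) or (c), its own $\Delta_z$ is the only such divisor with nonzero degree. The divisor $\Delta_z$ of (d) has degree one on (d) and degree zero on the other test types. Adding multiples of these divisors in this order, we can arrange that $n_0$ vanishes on all test types.

We show that $n_0=0$ by induction on the number of legs, using Proposition 5.1(i).

*Two legs.* The only types that are not test types are $\{(z;1),(\bar z;3)\}$ with $h(z)\ge1$. Raise the first leg. Put the branches $0,1$ on $z$ and $2,3,4$ on $\bar z$. In the relation
$$[01]+[23]=[02]+[13],$$
the first term is our type, the second is of kind (b), and the last two are (a). So $[01]=0$.

*Three or four legs, one of which can be raised.* Raise it. Put $0,1$ on that leg, and $2,3$ on two other distinct legs. Then
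$$[01]=[02]+[13]-[23],$$
and every term on the right has fewer legs.

*Three or four legs, none of which can be raised.* A leg $(z;1)$ can be raised if $h(z)\ge1$. A leg $(z;2)$ can be raised if $h(z)\ge2$ and $c(z)\ge1$. So the type is
$$\mathsf t_j=\{(z;2),\ ((j,0);1),\ ((m-j,0);1)\},\qquad h(z)=g,\quad c(z)=0.$$
Here $\mathsf t_1$ is the test type (d). For $2\le j\le m-1$, use the $5$-type
$$\{(z;2),\ ((1,0);1),\ ((j-1,0);1),\ ((m-j,0);1)\}.$$
Put $0,1$ on the first leg and $2,3,4$ on the others, in order. In the relation
$$[23]+[04]=[34]+[02],$$
the terms $[23]$ and $[34]$ are $n_0(\mathsf t_j)$ and $n_0(\mathsf t_1)$. The other two terms belong to three-leg types with a leg that can be raised, so they vanish. Thus $n_0(\mathsf t_j)=0$.

### Genus one

A suitable combination of $TN$ and $TR$ has $n_0=0$ and $n_1=-2$ identically. Use it to make $n_1$ vanish on the one-leg type $\{((d,g-1);4)\}$.

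If $g=p(d-1)$, we also normalize the exceptional type
$$\mathsf e=\{((d-1,g-1);3),\ ((1,0);1)\}.$$
The divisor $\Delta_{(1,0)}$ has positive degree on $\mathsf e$ and degree zero on the one-leg type.

In this case it also has degree zero on every type of genus zero. Otherwise such a type would have a leg $((1,0);1)$, with the other legs adding up to $(d-1,p(d-1))$. A single such leg would have $\mu=3$ and $c=0$, contrary to (4.1). Several legs would have total $h$ less than $p(d-1)$. So we can arrange $n_1(\mathsf e)=0$ without disturbing the previous normalizations.

Now induct on the number of legs. Say that a leg $(z;\mu)$ is *flexible* if it can be raised, or if $\mu\ge2$ and $(z-(0,1);\mu+1)$ is a leg.

A type with a flexible leg is a merge of a $5$-type of genus one or two. If the type has at least two legs, another merge of the same $5$-type has fewer legs. By Proposition 5.1(ii), the two merges have the same value of $n_1$.

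By (4.1), the following legs are flexible:

* $(z;1)$ with $h(z)\ge1$;
* $(z;2)$ with $h(z)\ge2$;
* $(z;3)$ with $h(z)\ge3$ and $c(z)\ge2$.

For the last two cases we use that $p(m)$ is never $2$ or $5$.

The $h$'s add up to $g-1\ge3$. So a type with at least two legs and no flexible leg must be
$$\{(z;3),\ ((m,0);1)\},\qquad h(z)=g-1,\quad c(z)=1.$$
If $m=1$, this is $\mathsf e$. If $m\ge2$, it is a merge of the genus one $5$-type
$$\{(z;3),\ ((m-1,0);1),\ ((1,0);1)\}.$$
Another merge is $\{(z+(m-1,0);3),((1,0);1)\}$, whose first leg is flexible. Hence $n_1=0$ in all cases. This proves Proposition 6.1. ∎

## 7. Proof of Theorem A

Let $\mathcal L$ be a line bundle on $V^\circ$. It admits a $\mathbb C^*$-linearization, so away from $b=0$ it descends to $(V^\circ)'$. The locus $b=0$ has codimension $d$. Hence $\mathcal L$ is represented by the restriction of an invariant divisor $\alpha$ on $X$. By Proposition 6.1, we may modify $\alpha$ along the boundary so that $n_0=n_1=0$.

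**$\mathcal L$ is torsion on each $V_a$.** Fix $a$, and take a general plane $\Pi\subset\mathbb P^{d-1}$. Its preimage in $X_a'$ is the projective surface
$$S=\bigcup_\Gamma s_\Gamma(\Pi).$$
By §4, $\alpha$ is $\mathbb Q$-Cartier on $X'$ near $S$. All the $u_T$ vanish. By (4.2) and Lemma 3.3, $w(\Gamma)$ is a constant $w$. Thus the class
$$\beta=\alpha|_{X_a'}-w\cdot b^*\mathcal O(1)$$
is trivial on each plane $s_\Gamma(\Pi)$, and so it is numerically trivial on $S$.

A numerically trivial line bundle on a projective scheme has a power that is algebraically equivalent to zero. So $c_1(\beta)$ vanishes in $H^2(S)$, and hence on a neighbourhood of $S$. Since $X_a'\to U_a'$ is finite, it vanishes on $M\cap\mathcal N$ for some neighbourhood $\mathcal N$ of $\Pi$.

By Theorem B with $k=2$, $c_1(\beta)$ vanishes on $M$. By (3), it vanishes on $V_a'$. By Proposition 3.4, $\beta$ is torsion on $V_a'$. The pullback of $b^*\mathcal O(1)$ to $V_a\cap\{b\ne0\}$ is trivial, and $b=0$ has codimension $d$ in $V_a$. Hence $\mathcal L|_{V_a}$ is torsion.

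**$\mathcal L$ is torsion on $V^\circ$.** Choose $a$ generic over a countable field of definition of all the data. A trivialization of a power of $\mathcal L|_{V_a}$ specializes to one over a finite extension of the function field of $\mathcal A$. Taking norms shows that $\mathcal L$ is torsion on the generic fibre of $V^\circ\to\mathcal A$. So a power of $\mathcal L$ is represented by a vertical divisor.

The map $V^\circ\to\mathcal A$ is smooth, and its fibres are irreducible by Proposition 3.4. Every vertical divisor is therefore pulled back from $\mathcal A$. Finally, $\mathcal A$ is the complement of a hypersurface in $\mathbb P^d$, so its Picard group is finite.

Thus $\operatorname{Pic}V^\circ$ is torsion. By §1, $\operatorname{Pic}V_{d,g}$ is finite. ∎
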